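\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}
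\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title[Envelopes and K-stability of singular varieties]{Continuity of envelopes and uniform K-stability of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a polarized variety with log terminal singularities is uniformly K-stable if and only if its K-energy is coercive. This holds modulo any torus of automorphisms, and the optimal constants agree. The main ingredient is a proof of the envelope conjecture of Boucksom and Jonsson in residue characteristic zero: over a trivially or discretely valued field, plurisubharmonic envelopes are continuous on every normal projective variety.
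\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective variety with log terminal singularities and $L$ an ample line bundle. One expects an algebraic condition to decide whether $c_1(L)$ contains a standard K\"ahler metric. For Fano manifolds with $L=-K_X$ this was confirmed in \cite{CDS15}, \cite{Tian15}. A variational proof was given in \cite{BBJ21}, and Hisamoto \cite{His19} made it equivariant in order to cover Mabuchi's solitons.

These works assume that $X$ is smooth and that $L$ is anticanonical. The two assumptions have since been removed separately. Singular Fano varieties are treated in \cite{LTW22}, \cite{Li22a}, \cite{LXZ22}, \cite{HL23}. For a smooth $X$ and arbitrary $L$, the existence of a constant scalar curvature K\"ahler (cscK) metric follows from coercivity of the K-energy \cite{CC21}. Coercivity was characterized by strengthened stability conditions in \cite{Li22b}, \cite{BJ25}, \cite{DZ25}, and then by uniform K-stability itself by Trusiani \cite{Tru26}. According to \cite{Liu26}, uniformity cannot be dropped. Our aim is to remove both assumptions at once from the comparison between stability and coercivity.

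Let $T\subset\Aut(X,L)$ be a torus, possibly trivial. Denote by $M$ the K-energy and by $J_T$ the infimum of Aubin's J-functional along $T$-orbits. Consider the inequalities
\[
M\geq \gamma J_T-C,\qquad M^\NA\geq\gamma J_T^\NA,
\]
the first on invariant metrics of finite energy and the second on equivariant test configurations. Let $\gamma_T$ and $\gamma_T^\NA$ be the suprema of the admissible $\gamma\in\R$.

\begin{thmA}
For every polarized variety with log terminal singularities and every torus $T$ we have $\gamma_T=\gamma_T^\NA$. In particular, $(X,L)$ is $T$-uniformly K-stable if and only if its K-energy is coercive modulo $T$.
\end{thmA}

It follows from Theorem \ref{analytic facts} below that the K-energy of a uniformly K-stable $(X,L)$ has a minimizer. If $(X,L)$ is moreover $\Q$-Gorenstein smoothable, Theorem A supplies the hypothesis of the existence theorem of \cite{PTT23}, so $c_1(L)$ contains a singular cscK metric.

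The obstacle in the singular case is the Demailly type approximation, by which a geodesic ray is replaced with test configurations. It rests on the subadditivity of multiplier ideals, which fails on singular varieties. Boucksom and Jonsson isolated the missing statement as the \emph{envelope conjecture} \cite{BJ22}; see also \cite{BE21}. In residue characteristic zero it is known for smooth varieties \cite{BFJ16}, \cite{BJ22}. To our knowledge the singular case was open in general. We prove it.

\begin{thmB}
Let $K$ be a complete field, trivially or discretely valued, of residue characteristic zero. Let $X$ be a projective variety over $K$ which is normal, or more generally geometrically unibranch, and let $L$ be a semiample line bundle. Then the plurisubharmonic envelope of every continuous metric on $L^\an$ is continuous.
\end{thmB}

For ample $L$ over an algebraically closed trivially valued field, \cite{BJ22} shows that this property is equivalent to each of three basic statements: normalized psh functions form a compact set, the space of finite energy potentials is complete, and every probability measure of finite energy is a Monge--Amp\`ere measure. All three therefore hold on unibranch varieties in characteristic zero.

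Theorem B comes from a non-Archimedean analogue of the theorem of Forn\ae ss and Narasimhan \cite{FN80}: a bounded metric $\phi$ which is psh on a resolution is psh on $X$. We construct sections by induction on closed subsets of $X$, a scheme familiar from ampleness criteria such as \cite{BBT23}. One cannot require these sections to lie in the multiplier ideal of $k\phi$, because this property is lost in passing from one stratum to the next. The new point is to require only a fixed fraction $\theta$ of the singularity of $\phi$, measured relative to a Fubini--Study majorant $\psi$. Each step of the induction divides $\theta$ by a constant which does not depend on $\psi$. Thus from $\psi$ we obtain a new majorant, essentially below $\theta\phi+(1-\theta)\psi$, and iteration converges to $\phi$.

The rest of the proof of Theorem A owes much to the smooth case. The overall plan is that of \cite{BBJ21} and \cite{His19}. The lower bound of the entropy by an exponential integral, and the perturbation by $\beta^{-1}$ times the log discrepancy, are ideas of Darvas and Zhang \cite{DZ25}. The use of positive intersection products for the entropy goes back to C.~Li \cite{Li22b}. For smooth $X$, the approximation in Proposition \ref{entropy approximation} is in substance due to \cite{Tru26}. We give a complete proof because our test configurations must descend to the singular variety.

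We do not study the regularity of minimizers, and we do not treat valued fields which are non-discrete or of positive residue characteristic.

\section{K-energy of a log terminal variety}

\subsection{Notation}

In this section and in Section \ref{variational}, $X$ is a complex projective variety of dimension $n$ with log terminal singularities, $L$ is ample, and $V=L^n$. Let $S$ be the compact part of $T$, and $N_\R$ the real span of its one-parameter subgroups. We normalize $dd^c\log|z|^2=\delta_0$.

Fix $S$-invariant smooth metrics on $L$ and $K_X$, with curvature forms $\omega$ and $\kappa$, where $\omega$ is K\"ahler. The metric on $K_X$ defines a measure $\nu_0$, which we normalize to have mass one. Fix a $T$-equivariant log resolution $\rho\colon Y\to X$, carrying an effective exceptional divisor $B$ such that $-B$ is $\rho$-ample. The support of $B$ is the exceptional locus. On $Y$ the density of $\nu_0$ is locally comparable to $\prod|z_i|^{2a_i}$ with $a_i>-1$.

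\subsection{Finite energy metrics}

Let $\cE^1$ be the space of $\omega$-psh functions of finite energy, with its strong topology \cite{BBEGZ19}. Put $\omega_u=\omega+dd^cu$, $\MA(u)=V^{-1}\omega_u^n$ and $\bar S=-nV^{-1}K_X\cdot L^{n-1}$. Define
\begin{gather*}
E(u)=\frac1{(n+1)V}\sum_{i=0}^n\int_Xu\,\omega_u^i\wedge\omega^{n-i},\qquad J(u)=\sup_Xu-E(u),\\
R(u)=\bar SE(u)+\frac1V\sum_{i=0}^{n-1}\int_Xu\,\kappa\wedge\omega_u^i\wedge\omega^{n-1-i}.
\end{gather*}
The K-energy is $M=\Ent+R$, where $\Ent(u)\geq0$ is the entropy of $\MA(u)$ relative to $\nu_0$. Both $R$ and $M$ are unchanged by adding constants. We use the following known facts.

\begin{thm}\label{analytic facts}
\begin{enumerate}
\item Functions in $\cE^1$ have zero Lelong numbers on $Y$ \cite{BBEGZ19}.
\item The set $\{u\in\cE^1:\sup u=0,\ \Ent(u)\leq C\}$ is strongly compact \cite{BBEGZ19}. The functional $R$ is strongly continuous and $M$ is lower semicontinuous.
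\item Along psh geodesics in $\cE^1$, $E$ is affine and $M$ is convex \cite{DL22}, \cite{PTT23}.
\end{enumerate}
\end{thm}

For $\sigma\in T$ and $S$-invariant $u$, we write $\sigma^*u$ for the potential of the pulled back metric on $L$, and set $J_T(u)=\inf_{\sigma\in T}J(\sigma^*u)$. The differences $E(\sigma^*u)-E(u)$ and $M(\sigma^*u)-M(u)$ are independent of $u$ and linear in $\log|\sigma|^2\in N_\R$. The second one is the Futaki invariant. From the statement for $E$ we get
\begin{equation}\label{monotone J}
u\leq v\quad\Longrightarrow\quad J_T(u)\leq J_T(v)+E(v)-E(u).
\end{equation}

\begin{lem}\label{R estimate}
There is a constant $C$ such that, for $u\leq v\leq0$ in $\cE^1$ and $D=E(v)-E(u)$,
\[
|R(v)-R(u)|\leq C\bigl(D+\sqrt{D\,|E(u)|}\bigr).
\]
In particular $|R|\leq C_0J$ on $\cE^1$ for some constant $C_0$.
\end{lem}

\begin{proof}
By truncation we may assume that $u,v$ are bounded. Since $\pm\kappa\leq C\omega$, it suffices to estimate $\int(v-u)\,\omega\wedge\Theta$ for $\Theta=\omega_u^i\wedge\omega_v^{n-1-i}$. Integration by parts gives
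\[
\int(v-u)\,\omega\wedge\Theta=\int(v-u)\,\omega_v\wedge\Theta+\int d(v-u)\wedge d^cv\wedge\Theta .
\]
The first term is at most $(n+1)VD$. So is
\[
\int d(v-u)\wedge d^c(v-u)\wedge\Theta=\int(v-u)(\omega_u-\omega_v)\wedge\Theta .
\]
With $w=(u+v)/2$ we also have
\[
\int dv\wedge d^cv\wedge\Theta\leq\int(-v)\,\omega_v\wedge\Theta\leq2^n\int(-w)\,\omega_w^n\leq2^n(n+1)V|E(u)|.
\]
The Cauchy--Schwarz inequality gives the estimate. The last assertion is the case $v=0$.
\end{proof}

\subsection{Uniform K-stability}

We follow \cite{BHJ17}, \cite{BJ22}. Let $X^\an$ be the Berkovich space of $X$ for the trivial absolute value on $\C$. Let $X^\dv$ be the set of divisorial valuations, including the trivial one, and $A_X\geq0$ the log discrepancy. Up to pull-back, semiample test configurations correspond to the \emph{Fubini--Study functions}
\[
\psi=\max_i\bigl(k^{-1}\log|s_i|+\lambda_i\bigr)
\]
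on $X^\an$. Here the nonzero sections $s_i\in H^0(X,kL)$ have no common zeros and $\lambda_i\in\Q$. The test configuration is $T$-equivariant when the $s_i$ can be taken to be eigenvectors, and we then say that $\psi$ is $T$-invariant. It defines the ray of $\omega$-psh functions
\[
\psi^t=k^{-1}\log\sum_i|s_i|^2e^{k\lambda_it}.
\]
We have $J^\NA(\psi)=\sup\psi-E^\NA(\psi)$, where the supremum is attained at the trivial valuation, and
\[
M^\NA=\Ent^\NA+R^\NA,\qquad\Ent^\NA(\psi)=\int A_X\,\MA(\psi).
\]
By \cite{BHJ19}, the slopes of $E,J,R$ along $\psi^t$ are $E^\NA,J^\NA,R^\NA$. The slope of $M$ is $M^\NA$ along any smooth strictly positive ray compatible with the ample model of $\psi$. Such a ray differs from $\psi^t$ by a bounded function.

For $\xi\in N_\R$, the twist $\psi_\xi$ is obtained by replacing $\lambda_i$ with $\lambda_i+\langle\alpha_i,\xi\rangle$, where $k\alpha_i$ is the weight of $s_i$. Put $J_T^\NA(\psi)=\inf_\xi J^\NA(\psi_\xi)$.

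\begin{dfn}
Let $\gamma_T$ be the supremum of $\gamma\in\R$ such that $M-\gamma J_T$ is bounded below on the $S$-invariant part of $\cE^1$. Let $\gamma_T^\NA$ be the supremum of $\gamma\in\R$ such that $M^\NA(\psi)\geq\gamma J_T^\NA(\psi)$ for every $T$-invariant $\psi$. We call $M$ coercive modulo $T$ if $\gamma_T>0$, and $(X,L)$ $T$-uniformly K-stable if $\gamma_T^\NA>0$.
\end{dfn}

The next formula is due to Hisamoto for manifolds; see \cite{His19}.

\begin{lem}\label{slope JT}
For $T$-invariant $\psi$ we have $\lim_{t\to\infty}J_T(\psi^t)/t=J_T^\NA(\psi)$. Consequently $\gamma_T\leq\gamma_T^\NA$.
\end{lem}

\begin{proof}
Write $\xi=\log|\sigma|^2$ and $E(\sigma^*u)-E(u)=\langle b,\xi\rangle$. Uniformly in $t$ and $\sigma$,
\[
J(\sigma^*\psi^t)=\max_i\bigl(\lambda_it+\langle\alpha_i,\xi\rangle\bigr)-\langle b,\xi\rangle-E(\psi^t)+O(1).
\]
The right-hand side is $tJ^\NA(\psi_{\xi/t})+o(t)$, uniformly in $\xi$. Take the infimum over $\xi$. The inequality $\gamma_T\leq\gamma_T^\NA$ now follows from the slope formula for $M$.
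\end{proof}

\section{Continuity of envelopes}

In this section $K$ is as in Theorem B, and a variety is an integral projective $K$-scheme. The section is independent of the previous one.

\subsection{The descent theorem}

We write line bundles and metrics additively. A metric $\psi$ on $L$ gives each $s\in H^0(X,kL)$ a norm, with $\log|s|_\psi=\log|s|-k\psi$. For a $\Q$-line bundle $L$, let $\FS(L)$ be the set of metrics $\max_i(k^{-1}\log|s_i|+\lambda_i)$, where the $s_i\in H^0(X,kL)$ have no common zeros and $\lambda_i\in\Q$. These metrics are continuous, and the class is stable under maxima, sums and pull-backs. The envelope of a continuous metric $f$ is
\[
P(f)=\sup\{\psi\in\FS(L):\psi\leq f\}.
\]
By Dini's lemma this is also the supremum of the psh metrics below $f$; see \cite{BE21}. The main result of the section is the following.

\begin{thm}\label{descent}
Let $\rho\colon Y\to X$ be a surjective morphism of varieties with geometrically connected fibres, with $Y$ smooth. Let $L$ be ample on $X$, let $H$ be ample on $Y$, and fix $\phi_H\in\FS(H)$. Suppose that a bounded metric $\phi$ on $\rho^*L$ is the limit of a decreasing sequence $\phi_j$ such that
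\[
\phi_j+\e_j\phi_H\in\FS(\rho^*L+\e_jH),\qquad\e_j\in\Q_{>0},\quad\e_j\to0 .
\]
Then for every continuous metric $g>\phi$ on $\rho^*L$ there is $\psi\in\FS(L)$ with $\phi<\rho^*\psi<g$.
\end{thm}

The trivially valued case of both this theorem and Theorem B reduces to the discretely valued one. Indeed, let $X$ be defined over a trivially valued field $\kk$, and put $K=\kk((\tau))$. The projection $X_K^\an\to X^\an$ has a continuous section $v\mapsto\tilde v$, the Gauss extension, given by $|\sum f_i\tau^i|(\tilde v)=\max_i|f_i|(v)e^{-i}$. Both maps commute with morphisms and pull back Fubini--Study metrics to Fubini--Study metrics. So we may pull the data back by the projection and restrict the conclusion along the section.

From now on $K=\kk((\tau))$, $K^\circ=\kk[[\tau]]$ and $\log|\tau|=-1$.

\begin{proof}[Proof of Theorem B, assuming Theorem \ref{descent}]
Some multiple of $L$ is the pull-back of an ample line bundle under a surjection $X\to X_1$ with geometrically connected fibres. Take a resolution $Y\to X$. Since $X$ is geometrically unibranch, the fibres of $Y\to X_1$ are geometrically connected. We omit pull-backs from the notation.

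Let $P_j=P(f+\phi_H/j)-\phi_H/j$, the envelope being taken on $Y$ for the ample class $L+H/j$. Then $P(f)\leq P_{j+1}\leq P_j\leq f$. By the smooth case \cite[Section 8]{BFJ16}, $P_j+\phi_H/j$ is a uniform limit of Fubini--Study metrics. Choose $\phi_j$ with $\phi_j+\phi_H/j\in\FS(L+H/j)$ and
\[
P_j+2^{-j}\leq\phi_j\leq P_j+2^{1-j}.
\]
This sequence decreases to a metric $\phi$ with $P(f)\leq\phi\leq f$. For rational $\e>0$, Theorem \ref{descent} gives a Fubini--Study metric $\psi$ on $X_1$ with $\phi<\psi<f+\e$. Hence $\psi-\e\leq P(f)\leq\psi$, and $P(f)$ is a uniform limit of continuous metrics.
\end{proof}

\subsection{Three lemmas}

Models are flat and projective over $K^\circ$. Log resolutions exist by \cite{Tem08}. For a variety $W$, let $W^\dv\subset W^\an$ be the dense set of points $\ord_F/\ord_F(\tau)$, where $F$ is a component of the special fibre of a normal model. A line bundle on a model defines a metric. If the model is normal, a section has norm at most one everywhere if and only if this holds at the points given by the components of its special fibre, and this means that the section extends to the model.

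A regular model $\cW$ of a smooth variety $W$ has a log discrepancy function $A_\cW$ on $W^\dv$. For each divisor $D$ on $\cW$ we have $v(D)\leq CA_\cW(v)$. In particular $A_\cW$ is bounded below by a positive constant. Changing $\cW$ changes $A_\cW$ by a bounded function. For each $W$ we fix one regular model and denote its log discrepancy by $A_W$.

We keep the data of Theorem \ref{descent}. Connectedness of the fibres is used only in the next lemma.

\begin{lem}\label{fibres}
The metric $\phi$ is the pull-back of a bounded upper semicontinuous metric on $L$, again denoted by $\phi$.
\end{lem}

\begin{proof}
Two points of $Y^\an$ over the same $x\in X^\an$ lift to rational points of the fibre over a complete algebraically closed extension of the residue field of $x$. They are joined by a chain of images of smooth projective curves in that fibre. Let $\Gamma$ be one of these curves. On $\Gamma$ the bundle $\rho^*L$ is trivial, so $\phi_j$ is a continuous function with $dd^c\phi_j\geq-\e_j\,dd^c\phi_H$.

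For a point $\eta\in\Gamma^\an$ of type 2, Green's formula \cite{Thu05} gives $\sup_\Gamma\phi_j\leq\phi_j(\eta)+C_\eta\e_j$. Thus $\phi(\eta)=\sup_\Gamma\phi$. Since such points are dense and $\phi_j$ is continuous, $\phi_j\geq\sup_\Gamma\phi$ everywhere on $\Gamma^\an$. Hence $\phi$ is constant on $\Gamma^\an$, and therefore on the fibres of $Y^\an\to X^\an$. The latter is a continuous surjection of compact Hausdorff spaces, so upper semicontinuity descends.
\end{proof}

\begin{lem}\label{discrepancy}
Let $W\to U$ and $W'\to U$ be surjective morphisms of varieties, with $W,W'$ smooth and $W\to U$ generically finite. There is $a\geq1$ with the following property. If $w'\in W'^{\,\dv}$ and $w\in W^\an$ have the same image in $U^\an$, then $w\in W^\dv$ and $A_W(w)\leq aA_{W'}(w')$.
\end{lem}

\begin{proof}
The common image $v$, and hence $w$, is divisorial by Abhyankar's inequality. For a nonzero rational top form $\eta$ on $W$ and a regular model $\cW$, put
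\[
\ell_\eta(w)=A_\cW(w)-1+w(\operatorname{div}_\cW\eta),
\]
where $\eta$ is viewed as a rational section of $\omega_{\cW/K^\circ}$. This is the order of $\eta$ as a relative logarithmic form along the divisor defining $w$, divided by the order of $\tau$. It depends only on the valuation and the form \cite{MN15}.

Let $\eta$ be a top form on $U$, let $y_1,\dots,y_r$ be a transcendence basis of $K(W')$ over $K(U)$, and put $\eta'=\eta\wedge d\log y_1\wedge\dots\wedge d\log y_r$. Logarithmic forms pull back to logarithmic forms. A finite extension of discrete valuations of residue characteristic zero is tame, so it preserves the logarithmic order of a top form. Therefore
\[
\ell_\eta(w)=\ell_\eta(v)\leq\ell_{\eta'}(w')\leq C_\eta A_{W'}(w')-1 .
\]
Choose $\cW$ mapping to a model of $U$, and cover the latter by finitely many affine open sets. On each of them take a nonzero form $\eta=df_1\wedge\dots\wedge df_{\dim U}$ with $f_i$ regular. If the centre of $v$ lies in this open set, then $w(\operatorname{div}_\cW\eta)\geq0$, so $A_\cW(w)\leq C_\eta A_{W'}(w')$. The bounded difference $A_W-A_\cW$ is absorbed because $A_{W'}$ has a positive lower bound.
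\end{proof}

The third lemma is a standard extension property; compare \cite{Zha95}.

\begin{lem}\label{extension}
Let $Z'\subset Z\subset X$ be reduced closed subschemes and $\psi\in\FS(L)$. There are $m$ and $C$ such that, for every positive multiple $k$ of $m$, each $s\in H^0(Z',kL)$ with $\log|s|_\psi\leq0$ extends to $\tilde s\in H^0(Z,kL)$ with $\log|\tilde s|_\psi\leq C$.
\end{lem}

\begin{proof}
Write $\psi=m^{-1}\max_i\log|s_i|$, with $m$ so large that $H^0(Z,kL)\to H^0(Z',kL)$ is onto for all positive multiples $k$ of $m$. In $\bigoplus_{m\mid k}H^0(Z',kL)$, the sections of norm at most one are integral over the $K^\circ$-algebra generated by the $s_i$. By excellence they form a finite module over it. Choose finitely many homogeneous generators of its part of positive degree and extend each of them to $Z$. Every $s$ is a combination of the generators whose coefficients are polynomials in the $s_i$ over $K^\circ$. The same combination of the extensions has the required bound.
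\end{proof}

\subsection{Multiplier ideals}\label{multiplier}

We use the restriction theorem, subadditivity and Nadel vanishing \cite[Chapter 9]{Laz04}. They hold on regular models over $K^\circ$; see \cite[Appendix A]{JM12}, \cite[Appendix B]{BFJ16} and \cite{Mur25}.

Let $W\to Y$ be a morphism from a smooth variety, and let $\pi\colon W\to X$ be its composite with $\rho$. Let $E=\sum e_iE_i$ be an effective divisor with simple normal crossing support. Assume that
\begin{equation}\label{ample}
k_1\pi^*L-E-K_W\quad\text{is ample for some positive integer }k_1 .
\end{equation}
Take $\psi\in\FS(L)$ with $u:=\phi-\psi<0$. Choose a regular model $\cW$ on which $\psi$ and $\phi_H$ are given by semiample $\Q$-line bundles $\cL$ and $\cH$. We also require that the closure $\cE=\sum e_i\cE_i$ of $E$, together with the special fibre, has simple normal crossing support.

By Dini's lemma, $u_j:=\phi_j-\psi<0$ for large $j$. So $u_j=m_j^{-1}\log|\fa_j|$ on $W^\an$, where $\fa_j\subset\cO_\cW$ contains a power of $\tau$ and $m_j(\cL+\e_j\cH)\otimes\fa_j$ is globally generated. For rational $\lambda>0$ set $\cJ_j(\lambda)=\cJ(\fa_j^{\lambda/m_j})$. A local regular function $f$ belongs to it if and only if
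\begin{equation}\label{valuative}
\log|f|<\lambda u_j+A_\cW
\end{equation}
at all divisorial points centred in the domain of $f$. In particular these ideals decrease with $j$.

\begin{lem}\label{J}
For each $\lambda$ the sequence $\cJ_j(\lambda)$ is stationary. Its limit $\cJ(\lambda)$ has the following properties, where $k$ is any integer such that $k\cL$ is a line bundle.
\begin{enumerate}
\item If $f\in\cJ(\lambda)$, then $\log|f|\leq\lambda u+A_\cW$ at divisorial points. Conversely, the strict inequality at all divisorial points implies $f\in\cJ(\lambda)$.
\item We have $\log|\cJ(\lambda)|\geq\lambda u$ on $W^\an$. There is a line bundle $G$, independent of $\lambda$ and $k$, such that $(k\cL+G)\otimes\cJ(\lambda)$ is globally generated for $k\geq\lambda$.
\item If $\log|f|<\lambda u+A_{\cE_i}$ at the divisorial points of $E_i$, then $f\in\cJ(\lambda)+\cO(-\cE_i)$.
\item If $c\geq\max_ie_i$, then $\cJ(\lambda)\cap\cO(-\cE)\subset\cJ\bigl(\lambda/(c+2)\bigr)\cdot\cO(-\cE)$.
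\item There is $N$, independent of $\lambda$ and $k$, such that $\tau^N$ annihilates the module $H^1(\cW,(k\cL-\cE)\otimes\cJ(\lambda))$ for $k\geq\lambda+k_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cA$ be very ample on $\cW$, and choose $G$ with $G-K_\cW-(\dim W)\cA-\cH$ ample. By Nadel vanishing and Castelnuovo--Mumford regularity, $(k\cL+G)\otimes\cJ_j(\lambda)$ is globally generated if $k\geq\lambda$ and $\lambda\e_j\leq1$. Since $u$ is bounded, the $\cJ_j(\lambda)$ contain a common power of $\tau$. Their modules of sections thus decrease between two lattices, and they are stationary. So are the ideals.

Assertion (1) follows from \eqref{valuative}, as $u_j$ decreases to $u$. For (2), write $\lambda/m_j=p/q$. Subadditivity gives $\fa_j^p\subset\cJ(\fa_j^p)\subset\cJ_j(\lambda)^q$, whence $\log|\cJ_j(\lambda)|\geq\lambda u_j\geq\lambda u$.

In (3) we have $u\leq u_j$, so $f|_{\cE_i}$ lies in the multiplier ideal of $(\fa_j|_{\cE_i})^{\lambda/m_j}$. By the restriction theorem this ideal is contained in $\cJ_j(\lambda)\cdot\cO_{\cE_i}$.

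For (4), let $f=gz\in\cJ(\lambda)$, where $z$ is a local equation of $\cE$. Since $(\cW,\cE_\red)$ is log canonical, $-\log|z|\leq cA_\cW$. Hence $\log|g|\leq\lambda u+(c+1)A_\cW$. As $\log|g|\leq0$,
\[
\log|g|\leq\frac{\log|g|}{c+2}<\frac{\lambda}{c+2}\,u+A_\cW,
\]
and (1) applies.

For (5), put $\cL_1=k_1\cL-\cE-K_\cW$. By \eqref{ample}, for some $l$ the base ideal $\fc$ of $l\cL_1-\cA$ contains a power $\tau^N$. Write
\[
k\cL-\cE-K_\cW=\lambda(\cL+\e_j\cH)+\tfrac1l(l\cL_1-\cA)+\bigl[(k-k_1-\lambda)\cL+\tfrac1l\cA-\lambda\e_j\cH\bigr].
\]
The bracket is ample for large $j$. By Nadel vanishing, $H^1((k\cL-\cE)\otimes\cJ')=0$ for $\cJ'=\cJ(\fa_j^{\lambda/m_j}\fc^{1/l})$. Since $\tau^N\cJ(\lambda)\subset\cJ'\subset\cJ(\lambda)$, multiplication by $\tau^N$ factors through this group.
\end{proof}

\subsection{Approximation with a bounded loss}

We come to the key step. It is essential that $\theta$ is chosen before $\psi$.

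\begin{prop}\label{key}
Let $Z\subset X$ be a reduced closed subscheme, and let $W_1,\dots,W_r$ be smooth varieties with morphisms to $Z$. There is a rational $\theta\in(0,1]$ with the following property. Let $\psi\in\FS(L)$ satisfy $u:=\phi-\psi<0$. Let $x\in Z^\an$, $\e>0$, and let $m$ be a positive integer. Then there are a positive multiple $k$ of $m$ and $s\in H^0(Z,kL)$ such that
\begin{itemize}
\item[(a)] $\log|s|_\psi(x)\geq k(u(x)-\e)$;
\item[(b)] $\log|s|_\psi\leq0$ on $Z^\an$;
\item[(c)] $\log|s|_\psi\leq\theta ku+A_{W_l}$ on $W_l^\dv$ for $l=1,\dots,r$.
\end{itemize}
\end{prop}

\begin{proof}
We may always replace $m$ by a multiple. It suffices to obtain (a)--(c), for arbitrarily large $k$, up to additive constants independent of $k$. Indeed, multiplication by a fixed power of $\tau$ then restores (b) and (c), and the loss in (a) is absorbed in $k\e$. We use Noetherian induction on $Z$, for all finite families $(W_l)$ at once. The empty case is trivial.

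\smallskip
\emph{Step 1: a cover of one component.} Nothing in this step depends on $\psi$. Let $U$ be an irreducible component of $Z$, with normalization $U^\nu$. Take a subvariety of $Y$ which is generically finite over $U$, and resolve it. We get a smooth $W_0\to Y$ and a map $\pi_0\colon W_0\to U$, generically finite of some degree $d$. Since $\pi_0^*L$ is big, $\pi_0^*L-F_0$ is ample for an effective $\Q$-divisor $F_0$.

Choose a nonzero section $h$ of a multiple of $L|_U$ whose zero set $U'$ contains
\begin{itemize}
\item $\pi_0(F_0)$ and the non-normal locus of $U$;
\item the intersection of $U$ with the other components of $Z$;
\item those images of the $W_l$ which are proper subvarieties of $U$.
\end{itemize}
Let $Z'\subsetneq Z$ be the reduced union of $U'$ and the other components. Each $W_l$ either maps onto $U$ or maps into $Z'$.

Blowing up $W_0$ over $U'$, we obtain $\pi\colon W\to U$ with $W$ smooth and $\pi^{-1}(U')$ a simple normal crossing divisor. There is an effective $\Q$-divisor $F$ with support exactly $\pi^{-1}(U')$ such that $\pi^*L-F$ is ample. Indeed, add to the pull-back of $F_0$ a small relatively anti-ample exceptional divisor and a small multiple of $\operatorname{div}\pi^*h$.

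The ideal $I_{Z'}\subset\cO_Z$ maps isomorphically onto $I_{Z'}\cO_U$, and $\cO_{U^\nu}/I_{Z'}\cO_U$ is supported on $U'$. Hence there is $p$ such that:
\begin{itemize}
\item[$(\dagger)$] every section of $kL$ on $U^\nu$ which is divisible by $h^p$ comes from a section on $Z$ vanishing on $Z'$.
\end{itemize}
Put $E=k_1F=\sum e_iE_i$, with $k_1$ so large and divisible that \eqref{ample} holds and $E\geq p\operatorname{div}\pi^*h$. Let $c=1+\sum e_i$. Let $a\geq1$ be a rational number which works in Lemma \ref{discrepancy} for $W$ and every $W_l$ mapping onto $U$.

Apply the induction hypothesis to $Z'$ and to the family formed by the $E_i$ and those $W_l$ which map into $Z'$. It gives a number $\theta'$. We shall prove the proposition with
\[
\theta=\min\Bigl\{\frac1{2ad},\ \frac{\theta'}{ac(c+2)}\Bigr\}.
\]
Now fix $\psi$, and take $\cW,\cL,\cJ(\lambda)$ as in Subsection \ref{multiplier}. We assume that $m\cL$ is a line bundle.

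\smallskip
\emph{Step 2: returning from $W$ to $U$.} For $s'\in H^0(W,k\pi^*L)$, let $c_i(s')\in H^0(U^\nu,ikL)$, $1\leq i\leq d$, be the coefficients of its characteristic polynomial over $K(U)$. If $s'$ vanishes along $E$, each $c_i(s')$ is divisible by $h^p$, so $(\dagger)$ applies.

Suppose that $s'\in H^0(\cW,k\cL\otimes\cJ(\lambda))$. At a divisorial point $v$ of $U$ we have
\[
|c_i(s')|_\psi(v)\leq\max_{\pi(w)=v}|s'|_\psi(w)^i .
\]
Thus $\log|c_i(s')|_\psi\leq0$, everywhere by density. Let $W_l$ map onto $U$. By Lemmas \ref{J}(1) and \ref{discrepancy}, on $W_l^\dv$ we have $i^{-1}\log|c_i(s')|_\psi\leq\lambda u+aA_{W_l}+C$. The left-hand side is nonpositive, so
\begin{equation}\label{return}
\log|c_i(s')|_\psi\leq\frac1{ia}\log|c_i(s')|_\psi\leq\frac\lambda a\,u+A_{W_l}+C .
\end{equation}
Here $C$ does not depend on $k$, $\lambda$ or $s'$.

\smallskip
\emph{Step 3: the case $x\notin Z'^{\,\an}$.} Lift $x$ to $w\in W^\an$, which lies outside $E^\an$. Since $\pi^*L-F$ is ample, there are a multiple $k_2$ of $m$ and a section $s_2$ of $k_2\pi^*L-G|_W$ which vanishes along $E$ and not at $w$. After multiplication by a power of $\tau$, it is a section of $k_2\cL-G$ on $\cW$. We keep it fixed.

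Let $k'\geq k_2$ be a multiple of $m$. By Lemma \ref{J}(2), some section $s_1$ of $(k'\cL+G)\otimes\cJ(k')$ satisfies $\log|s_1|(w)\geq k'u(x)$. Put $s'=s_1s_2$ and $k=k'+k_2$. Then $s'\in H^0(\cW,k\cL\otimes\cJ(k'))$ vanishes along $E$, and $\log|s'|_\psi(w)\geq ku(x)-C$.

Since $s'$ is a root of its characteristic polynomial, some $i\leq d$ satisfies
\[
|c_i(s')|_\psi(x)\geq|s'|_\psi(w)^i .
\]
Let $s\in H^0(Z,ikL)$ be the extension of $c_i(s')$ by zero. It satisfies (a) and (b), up to constants. Condition (c) is trivial for the $W_l$ mapping into $Z'$. For the others it follows from \eqref{return}, since $k'/a\geq ik/(2ad)$.

\smallskip
\emph{Step 4: the case $x\in Z'^{\,\an}$.} The induction hypothesis gives, for arbitrarily large and divisible $k$, a section of $kL$ on $Z'$ satisfying (a)--(c) with $\theta'$. Extend it to $Z$ by Lemma \ref{extension}, and multiply by a power of $\tau$ independent of $k$. We obtain $\tilde s\in H^0(Z,kL)$ with $\log|\tilde s|_\psi\leq0$ on $Z^\an$ and
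\[
\log|\tilde s|_\psi<\lambda u+A_{\cE_i}\quad\text{on }E_i^\dv,\qquad\lambda:=\theta'k .
\]
Its pull-back to $W$ extends to a section of $k\cL$ on $\cW$. By Lemma \ref{J}(3), it lies locally in $\cJ(\lambda)+\cO(-\cE_i)$ for every $i$. Multiplying these inclusions, we find that $\tilde s^c$ lies locally in $\cJ(\lambda)+\cO(-\cE)$.

On an affine cover of $\cW$ write $\tilde s^c=f_\alpha+g_\alpha$, with $f_\alpha\in\cJ(\lambda)$ and $g_\alpha\in\cO(-\cE)$. Put $\lambda'=\lambda/(c+2)$. By Lemma \ref{J}(4), the cocycle $f_\alpha-f_\beta$ takes values in $(ck\cL-\cE)\otimes\cJ(\lambda')$. For large $k$ we have $ck\geq\lambda'+k_1$. By Lemma \ref{J}(5), $\tau^N(f_\alpha-f_\beta)=b_\alpha-b_\beta$ for local sections $b_\alpha$ of the same sheaf. The $\tau^Nf_\alpha-b_\alpha$ glue to a section
\[
s'\in H^0(\cW,ck\cL\otimes\cJ(\lambda')),\qquad s'\equiv\tau^N\tilde s^c\mod\cO(-\cE).
\]
By $(\dagger)$ we may define
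\[
s=\tau^N\tilde s^c+\frac1d\Tr\bigl(s'-\tau^N\tilde s^c\bigr)\in H^0(Z,ckL),
\]
where the trace term is extended by zero. On $Z'$ we have $s=\tau^N\tilde s^c$, and on $U$ we have $s=d^{-1}\Tr s'=-d^{-1}c_1(s')$. Note that $|d|=1$.

The first description gives (a) up to a constant. It also gives (b) on $Z'$, and (c) with $\theta'/c$ for the $W_l$ mapping into $Z'$, because $\log|s|_\psi\leq\log|\tilde s|_\psi$ there. By Step 2, the second description gives (b) on $U$, and (c) up to a constant for the remaining $W_l$, because $\lambda'/a\geq\theta ck$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Since $g-\phi$ is positive and lower semicontinuous, and model metrics are dense, we may assume that $g$ is given by a $\Q$-line bundle on a normal model of $Y$. Let $v_1,\dots,v_q\in Y^\dv$ be the points defined by the components of its special fibre. For $\psi\in\FS(L)$, the inequality $\rho^*\psi<g$ holds as soon as it holds at the $v_i$. It therefore suffices to show that
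\[
\Delta(\psi):=\max_i(\psi-\phi)(v_i)
\]
has infimum zero over all $\psi\in\FS(L)$ with $\psi>\phi$. Such $\psi$ exist because $\phi$ is bounded.

Apply Proposition \ref{key} to $Z=X$ and $W_1=Y$. Fix $\psi>\phi$, a rational $\e>0$, and $m\geq\max_iA_Y(v_i)/\e$. For each $x\in X^\an$ we get a section $s$ of some $kL$ such that $k^{-1}\log|s|+2\e>\phi$ at $x$. By Lemma \ref{fibres} this inequality holds on a neighbourhood of $x$. By compactness, the maximum of finitely many of these expressions is a metric $\psi'\in\FS(L)$ with $\psi'>\phi$. Condition (c) gives
\[
\Delta(\psi')\leq(1-\theta)\Delta(\psi)+3\e .
\]
Since $\theta>0$ is independent of $\psi$ and $\e$, the infimum of $\Delta$ is zero.
\end{proof}

\section{Variational approach and proof of Theorem A}\label{variational}

We return to the notation of Section 2, with $\C$ trivially valued. By Lemma \ref{slope JT} it remains to prove $\gamma_T^\NA\leq\gamma_T$. We first produce test configurations of $X$ with controlled entropy, and then compare them with a destabilizing ray.

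\subsection{Approximation of the entropy}

We need the following facts from \cite{BFJ09}. Let $\cL$ be a big $\Q$-line bundle on a smooth projective variety of dimension $n+1$. The volume is differentiable at $\cL$ with derivative $(n+1)\langle\cL^n\rangle$. The curve class $\langle\cL^n\rangle$ is continuous in $\cL$, and $\langle\cL^n\rangle\cdot\cL=\vol(\cL)$. Let $lP_l$ be the moving part of $|l\cL|$ on a resolution. Then $P_l^{n+1}\to\vol(\cL)$ and $P_l^n\to\langle\cL^n\rangle$ as $l$ becomes divisible. Finally, mixed intersection numbers of nef classes increase when a class is replaced by a nef class exceeding it by an effective divisor.

\begin{prop}\label{entropy approximation}
Let $\chi$ be a $T$-invariant Fubini--Study function, $\beta\in\Q_{>0}$ and $\e>0$. There is a $T$-invariant Fubini--Study function $\psi$ for $(X,L)$ such that
\[
\chi\leq\psi\leq\chi+\beta^{-1}A_X+\e\quad\text{on }X^\dv,
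\]
and
\[
\Ent^\NA(\psi)\leq\beta\bigl(E^\NA(\psi)-E^\NA(\chi)\bigr)+\e .
\]
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Add a large constant to $\chi$. Then $\chi$ is represented by a semiample and big $\Q$-line bundle $\cL_\chi$ on a smooth $T$-equivariant compactified test configuration $\cY\to\P^1$ of $Y$, dominating $Y\times\P^1$. Let $\tau$ be the coordinate on $\P^1$. Let $\cB$ and $\cK$ be the closures in $\cY$ of the divisors induced by $B$ and $K_{Y/X}$. We may assume that $\cY_0+\cB$ has simple normal crossing support.

Write $\cY_0=\sum b_iF_i$, with associated valuations $v_i\in X^\dv$. Put $D=\sum b_iA_X(v_i)F_i$ and $a(v)=\tilde v(D)$, where $\tilde v$ is the Gauss extension. Then
\begin{equation}\label{decomposition}
A_X(v)=a(v)+\tilde v(\cK)+\hat A(\tilde v),
\end{equation}
where $\hat A$ is the log discrepancy of the pair $(\cY,\cY_{0,\red})$. The coefficients of $\cK$ exceed $-1$, so $0\leq a\leq A_X$. The $\Q$-line bundle $\cL=\cL_\chi+\beta^{-1}D$ is big and represents $f=\chi+\beta^{-1}a$.

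Since $-B$ is $\rho$-ample, we can find $k_0$ and an effective divisor $G_0$ supported on $\cY_0$ such that $H:=G-\cB$ is ample, where $G:=k_0\cL_\chi+G_0$. Replace $k_0$, $G_0$ and $\cB$ by a common large multiple. Then $k_0\cL$ is a line bundle and $k_0\cL_\chi$ is globally generated. Moreover, by \cite[Section 11.2]{Laz04}, $(m\cL+H)\otimes\cJ(\|m\cL\|)$ is globally generated for all positive multiples $m$ of $k_0$.

For such $m$, the system $|m\cL+G|$ contains $|(m+k_0)\cL_\chi|$ up to a divisor supported on $\cY_0$. So its base locus lies in $\cY_0$. On an equivariant resolution of its base ideal write
\[
m\cL+G=M_m+Z_m,
\]
with $M_m$ free and $Z_m$ the fixed part. Here and below we omit pull-backs. Since $X$ is normal, sections of multiples of $\rho^*L$ come from $X$. Thus $M_m/(m+k_0)$ defines a $T$-invariant Fubini--Study function $\psi_m$ for $(X,L)$, and
\[
\chi\leq\psi_m\leq f+O(1/m).
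\]
The measure $\MA(\psi_m)$ gives the valuation of each component $F$ of the central fibre the mass $\ord_F(\tau)(M_m^n\cdot F)/(V(m+k_0)^n)$.

The base ideal of $|lm\cL|$ is contained in $\cJ(\|m\cL\|)^l$ by subadditivity. The global generation above therefore gives
\begin{equation}\label{squeeze}
mP_{lm}+H\leq M_m\leq m\cL+G ,
\end{equation}
where the differences are effective on a common model. For a nef class $N$ on $\cY$ it follows that
\[
m^n\langle\cL^n\rangle\cdot N\leq M_m^n\cdot N\leq\langle(m\cL+G)^n\rangle\cdot N .
\]
Nef classes span $N^1(\cY)$, so $m^{-n}M_m^n\to\langle\cL^n\rangle$ as curve classes on $\cY$. In the same way $m^{-n-1}M_m^{n+1}\to\vol(\cL)$.

\smallskip
\emph{Step 2: the first two terms of \eqref{decomposition}.} We have
\[
M_m^n\cdot Z_m=M_m^n\cdot(m\cL+G)-M_m^{n+1}=o(m^{n+1}),
\]
that is, $\int(f-\psi_m)\MA(\psi_m)\to0$. By concavity of $E^\NA$,
\begin{equation}\label{first term}
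\begin{aligned}
\int a\,\MA(\psi_m)&=\beta\int(\psi_m-\chi)\MA(\psi_m)+o(1)\\
&\leq\beta\bigl(E^\NA(\psi_m)-E^\NA(\chi)\bigr)+o(1).
\end{aligned}
\end{equation}
Away from $\cY_0$, the bundle $\cL$ is pulled back from the normal variety $X\times(\P^1\setminus\{0\})$, over which $\cB$ is exceptional. Hence $\vol(\cL+s\cB)=\vol(\cL)$ for $s\geq0$, and differentiability gives
\begin{equation}\label{orthogonal}
\langle\cL^n\rangle\cdot\cB=0 .
\end{equation}
Since $\cK\leq C\cB$, we obtain
\begin{equation}\label{second term}
\int\tilde v(\cK)\,\MA(\psi_m)\leq Cm^{-n}M_m^n\cdot\cB\longrightarrow0 .
\end{equation}

\smallskip
\emph{Step 3: the last term.} Choose a free line bundle $G'$ on $\cY$ such that $(n+1)G'-K_\cY-\cY_{0,\red}-\cY_\infty$ is free. On a higher model, let $(n+1)Q$ and $(n+1)Z'$ be the moving and fixed parts of $|(n+1)(m\cL+G+G')|$. Put $N_m=M_m+G'$. It is free, and $Q-N_m=Z_m-Z'$ is effective.

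Let $F$ be a component of the central fibre with $M_m^n\cdot F>0$. Take general sections $s_0,\dots,s_n$ of $m\cL+G$. They vanish along $F$ to order exactly $\ord_FZ_m$, and the $s_i/s_0$ restrict to algebraically independent functions on $F$. Hence
\[
\eta=d\log(s_1/s_0)\wedge\dots\wedge d\log(s_n/s_0)\wedge d\log\tau
\]
has a pole of order exactly one along $F$. On $\cY$, the product $\Omega=s_0\cdots s_n\,\eta$ is a regular section of $K_\cY+\cY_{0,\red}+\cY_\infty+(n+1)(m\cL+G)$. Comparing orders along $F$ gives
\[
\hat A(\ord_F)=(n+1)\ord_FZ_m-\ord_F(\operatorname{div}\Omega).
\]
By the choice of $G'$, we have $\ord_F(\operatorname{div}\Omega)\geq(n+1)\ord_FZ'$. Thus $\hat A(\ord_F)\leq(n+1)\ord_F(Q-N_m)$. Summing over $F$,
\begin{align*}
\frac1{n+1}\sum_F\hat A(\ord_F)\,(M_m^n\cdot F)&\leq M_m^n\cdot(Q-N_m)\\
&\leq N_m^n\cdot(Q-N_m)\leq Q^{n+1}-N_m^{n+1}.
\end{align*}
By differentiability of the volume,
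\begin{align*}
Q^{n+1}&\leq\vol(m\cL+G+G')\\
&=m^{n+1}\vol(\cL)+(n+1)m^n\langle\cL^n\rangle\cdot(G+G')+o(m^n).
\end{align*}
On the other hand, \eqref{squeeze} gives $N_m\geq mP_{lm}+H+G'$. Letting $l\to\infty$,
\[
N_m^{n+1}\geq m^{n+1}\vol(\cL)+(n+1)m^n\langle\cL^n\rangle\cdot(H+G').
\]
Since $G-H=\cB$, \eqref{orthogonal} shows that $Q^{n+1}-N_m^{n+1}=o(m^n)$. Therefore $\int\hat A(\tilde v)\,\MA(\psi_m)\to0$. Together with \eqref{decomposition}, \eqref{first term} and \eqref{second term}, this shows that $\psi=\psi_m$ works for large $m$.
\end{proof}

\subsection{A destabilizing ray}

Fix a real number $\gamma>\gamma_T$. We must show $\gamma_T^\NA\leq\gamma$, so we may assume $\gamma_T^\NA>-\infty$. Product configurations from $T$ have $J_T^\NA=0$, so their Futaki invariants are nonnegative, hence zero. Thus $M$ is $T$-invariant.

There are $S$-invariant $u_j\in\cE^1$ with $M(u_j)-\gamma J_T(u_j)\to-\infty$. Moving $u_j$ in its orbit and adding a constant, we arrange $J(u_j)\leq J_T(u_j)+1$ and $\sup u_j=0$. Then $M(u_j)-\gamma J(u_j)\to-\infty$. Since $M\geq-C_0J$, the numbers $t_j=J(u_j)$ tend to infinity.

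Let $u_j^t$, $0\leq t\leq t_j$, be the psh geodesic from $0$ to $u_j$. It is $S$-invariant. By the comparison principle it is nonincreasing in $t$, so $\sup u_j^t=0$. Also $E(u_j^t)=-t$. Convexity gives $M(u_j^t)\leq\gamma t+M(0)$ for large $j$. By \eqref{monotone J},
\[
J_T(u_j^t)\geq J_T(u_j)-(t_j-t)\geq t-1 .
\]
The entropy of $u_j^t$ is bounded for bounded $t$, by Lemma \ref{R estimate}. The paths have unit speed for the $d_1$-distance. By Theorem \ref{analytic facts} and Ascoli's theorem, a subsequence converges strongly to an $S$-invariant psh ray $u^t$ with
\begin{equation}\label{ray}
\sup u^t=0,\quad E(u^t)=-t,\quad M(u^t)\leq\gamma t+M(0),\quad J_T(u^t)\geq t-1 .
\end{equation}

Put $t=-\log|\tau|^2$ and $\Phi(y,\tau)=u^t(\rho(y))$. Since $\Phi\leq0$, it extends to a $\rho^*\omega$-psh function on the product of $Y$ and the unit disc. By Theorem \ref{analytic facts}(1), its Lelong numbers vanish outside $\{\tau=0\}$. So the multiplier ideal $\cJ(m\Phi)$ is a $T$-invariant flag ideal. For its local generators $f_i$, set
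\[
\Phi_m=m^{-1}\log\sum|f_i|^2,\qquad\phi_m(v)=-m^{-1}\tilde v(\cJ(m\Phi)).
\]
Up to bounded functions $\Phi_m$ is globally defined, and $\phi_m\leq0$ is a function on $Y^\an$. We recall the standard properties on the smooth variety $Y$; see \cite{Dem92}, \cite{DEL00} and \cite[Section 5]{BBJ21}.
\begin{itemize}
\item Near $\tau=0$ we have $\Phi\leq\Phi_m+C_m$, and $e^{m(\Phi_m-\Phi)}$ is locally integrable.
\item By subadditivity, $\phi_{2m}\leq\phi_m$.
\item By Nadel vanishing and Castelnuovo--Mumford regularity, there is an ample $H$ on $Y$ such that $(m\rho^*L+H)\otimes\cJ(m\Phi)$ is globally generated for all $m$. Thus $\phi_m\in\FS(\rho^*L+H/m)$, where $H$ carries the trivial metric.
\end{itemize}
We let $m$ run through powers of $2$.

\subsection{Demailly type approximation on a singular variety}

The functions $\phi_m$ are test configurations for perturbed polarizations of $Y$. Theorem \ref{descent} allows us to return to $(X,L)$.

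\begin{lem}\label{Demailly}
For every $m$ and $\e>0$ there is a $T$-invariant Fubini--Study function $\chi$ for $(X,L)$ such that $\chi\leq\phi_m+\e$ on $Y^\an$, and $u^t\leq\chi^t+C$ for $t\geq1$.
\end{lem}

\begin{proof}
Choose an integer $N$ with $\phi_m\geq-N$. The functions $\max(\phi_{m'},-N)$ belong to $\FS(\rho^*L+H/m')$, and they decrease to a bounded function $\phi\leq\phi_m$. Theorem \ref{descent} gives $\chi\in\FS(L)$ with $\phi<\chi<\phi_m+\e$.

Replace each section defining $\chi$ by its $T$-eigencomponents. This can only increase $\chi$. The components are linear combinations of translates of the section, and $\phi_m$ is $T$-invariant, so the upper bound persists. Hence we may take $\chi$ to be $T$-invariant.

By Dini's lemma, $\phi_{m'}<\chi$ for some $m'$. On a common log resolution of the two flag ideals this is an inequality of divisors. It gives $\Phi_{m'}\leq\chi^t+C$, and therefore $u^t\leq\chi^t+C$.
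\end{proof}

We now choose the parameters. Fix a large integer $\beta$ and $\delta\in(0,1)$. Consider the measure
\[
\nu=\nu_0\otimes e^{-\delta t}dt\qquad(t\geq1).
\]
On $Y$ times the disc it corresponds to $\nu_0\otimes|\tau|^{2\delta-2}\,i\,d\tau\wedge d\bar\tau$, up to a constant factor. It therefore has $L^p$-density for some $p>1$. Let $q$ be the conjugate exponent, and fix $m\geq q\beta(\beta-1)$. By H\"older's inequality,
\begin{equation}\label{integral 1}
\int e^{\beta(\beta-1)(\Phi_m-\Phi)}\,d\nu<\infty .
\end{equation}
Take $\e=\delta/(4\beta)$. Let $\chi$ be given by Lemma \ref{Demailly}, and let $\psi$ be obtained from $\chi$ by Proposition \ref{entropy approximation}. Then
\begin{equation}\label{bounds}
u^t\leq\psi^t+C\quad(t\geq1),\qquad\beta(\psi-\phi_m)\leq A_X+\delta/2\quad\text{on }X^\dv .
\end{equation}
The second inequality implies
\begin{equation}\label{integral 2}
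\int e^{\beta(\psi^t-\Phi_m)}\,d\nu<\infty .
\end{equation}
Indeed, pass to an equivariant log resolution of the two flag ideals. Along a component of the central fibre with multiplicity $b$ and valuation $v$, the integrand together with the density of $\nu$ behaves like $|z|^{2(e-1)}$, where
\[
e=b\bigl(A_X(v)+\delta-\beta(\psi-\phi_m)(v)\bigr)>0 .
\]
Along the horizontal divisors the exponents are those of the log terminal measure $\nu_0$.

Apply H\"older's inequality with exponents $\beta$ and $\beta/(\beta-1)$ to \eqref{integral 1} and \eqref{integral 2}. It shows that $e^{(\beta-1)(\psi^t-u^t)}$ is $\nu$-integrable. Hence along a sequence $t\to\infty$,
\[
\log\int_Xe^{(\beta-1)(\psi^t-u^t)}\,d\nu_0\leq\delta t .
\]
For these $t$, Jensen's inequality and the concavity of $E$ give
\begin{equation}\label{entropy bound}
\begin{aligned}
\Ent(u^t)&\geq(\beta-1)\int_X(\psi^t-u^t)\MA(u^t)-\delta t\\
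&\geq(\beta-1)\bigl(E(\psi^t)-E(u^t)\bigr)-\delta t .
\end{aligned}
\end{equation}

\begin{proof}[End of the proof of Theorem A]
Let $D=E^\NA(\psi)+1$, the slope of $E(\psi^t)-E(u^t)$. Since $u^t\leq\chi^t+C$, we have $E^\NA(\chi)\geq-1$. Thus $D\geq0$, and Proposition \ref{entropy approximation} gives
\begin{equation}\label{NA entropy}
\Ent^\NA(\psi)\leq\beta D+\e .
\end{equation}
From \eqref{ray}, \eqref{entropy bound} and $|R(u^t)|\leq C_0t$ we get $(\beta-1)D\leq\gamma+1+C_0$. So $D=O(1/\beta)$, uniformly in $\delta$.

Evaluating \eqref{bounds} at the trivial valuation gives $\sup\psi\leq2\e$, hence $J^\NA(\psi)\leq1+2\e$. By \eqref{monotone J}, \eqref{ray} and \eqref{bounds} we have $J_T(\psi^t)\geq t-Dt-o(t)$. Lemma \ref{slope JT} yields
\begin{equation}\label{norm}
1-D\leq J_T^\NA(\psi)\leq1+2\e .
\end{equation}

For a suitable constant $C'$ we have $u^t-t-C'\leq\psi^t+C-t-C'\leq0$. Lemma \ref{R estimate}, applied to this pair, gives
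\[
R(u^t)\geq t\bigl(R^\NA(\psi)-C_1(D+\sqrt D)\bigr)-o(t),
\]
where $C_1$ is independent of $\beta$ and $\delta$. Add this to \eqref{entropy bound}, divide by $t$, and use \eqref{ray}:
\[
\gamma\geq(\beta-1)D-\delta+R^\NA(\psi)-C_1(D+\sqrt D).
\]
Combined with \eqref{NA entropy}, this gives
\[
M^\NA(\psi)\leq\gamma+\delta+\e+D+C_1(D+\sqrt D).
\]
Let $\beta\to\infty$ and $\delta\to0$. By \eqref{norm}, we obtain $T$-equivariant test configurations of $(X,L)$ with $J_T^\NA\to1$ and $\limsup M^\NA\leq\gamma$. Therefore $\gamma_T^\NA\leq\gamma$. Since $\gamma>\gamma_T$ was arbitrary, $\gamma_T^\NA=\gamma_T$.
\end{proof}

\end{document}
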